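\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\def\QQ{{\mathbb Q}}
\def\Mcal{{\mathcal M}}
\def\Mbar{{\overline{\mathcal M}}}
\def\Ccal{{\mathcal C}}
\def\Dcal{{\mathcal D}}
\def\Gcal{{\mathcal G}}
\def\Hcal{{\mathcal H}}
\def\Kcal{{\mathcal K}}
\def\Pcal{{\mathcal P}}
\def\Rcal{{\mathcal R}}
\def\Scal{{\mathcal S}}
\def\Tcal{{\mathcal T}}
\def\Zcal{{\mathcal Z}}
\def\Sfrak{{\mathfrak S}}
\def\abold{{\mathbf a}}
\newcommand\rt{{\mathrm{rt}}}
\newcommand\ct{{\mathrm{ct}}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\im{\operatorname{Im}}
\newcommand\id{\operatorname{id}}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
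\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Top weight tautological relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Mcal_{g,n}^\rt$ be the moduli space of genus $g$ curves with rational tails. We compare the tautological relations in its cohomology with Pixton's $3$-spin relations. For every $g\ge 6$, the $(4g-4)$th external power of the Gross--Schoen cycle vanishes, but its part of top symplectic weight survives all $3$-spin relations. For every $g\ge 8$ we extend a relation of this kind to the moduli space of stable curves. In particular, Pixton's conjecture fails in cohomology for rational tails in every genus $g\ge6$, and for compact type in every genus $g\ge 8$.
\end{abstract}

\maketitle

\section{Introduction}
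The \textit{strata algebra} $\Scal_{g,n}$ has a basis of stable graphs decorated with $\kappa$ and $\psi$ classes. It maps onto the tautological subring of $H^*(\Mbar_{g,n};\QQ)$, and we are concerned with the kernel of this map. Pixton \cite{Pixton} wrote down an ideal $\Pcal_{g,n}\subset\Scal_{g,n}$, the \textit{$3$-spin relations}, which vanishes in cohomology \cite{PPZ} and in the Chow ring \cite{Janda}. \textit{Pixton's conjecture} says that there are no other relations. It was posed for the Chow ring of $\Mbar_{g,n}$. It is also studied in cohomology, and on the open subsets
$$\Mcal_{g,n}^\rt\subset\Mcal_{g,n}^\ct\subset\Mbar_{g,n}$$
of curves with rational tails and of compact type \cite{PTY,CLS}.

Two counterexamples have appeared recently. A preprint of OpenAI \cite{OpenAI} refutes the conjecture, in Chow and in cohomology, in genus $g=10^{60}$ with $3\binom g3$ markings. Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt \cite{CKPPPS} found a new relation in the cohomology of $\Mbar_{2,14}$. When the latter is glued into a higher genus, it lands in the span $\Zcal_{g,n}\subset \Scal_{g,n}$ of the graphs with no vertex of genus $g$, and this span is invisible on $\Mcal_{g,n}^\rt$. There remains the problem of deciding in which genera the conjecture holds for rational tails or compact type. As far as we know, no genus below $10^{60}$ was known to fail. We settle the cohomological problem for all $g\ge 6$ and all $g\ge 8$, respectively.

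Our relations come from one class. Let $\Ccal_g^n$ be the $n$th fibre power of the universal curve over $\Mcal_g$, with diagonals $\Delta_{ij}$ and relative canonical classes $K_i$, and put $\eta_i=K_i/(2g-2)$. The \textit{Gross--Schoen cycle} \cite{GS} is
\begin{equation}\label{eq:GS}
\Psi_{123}=\Delta_{12}\Delta_{13}-\Delta_{12}\eta_3-\Delta_{13}\eta_2-\Delta_{23}\eta_1+\eta_1\eta_2+\eta_1\eta_3+\eta_2\eta_3,
\end{equation}
and its $k$th external power is $\Psi^{[k]}=\Psi_{123}\Psi_{456}\cdots\Psi_{3k-2,3k-1,3k}$. The same expression defines an element of $\Scal_{g,n}$ for $n\ge 3k$.

\begin{atheorem}\label{athm:rt}
Let $4g-4\le k\le\binom g3$ and $n\ge 3k$. Then $\Psi^{[k]}$ vanishes in $H^{4k}(\Mcal_{g,n}^\rt)$, but it does not lie in $\Pcal_{g,n}+\Zcal_{g,n}$. Hence the $3$-spin relations are incomplete in the cohomology of $\Mcal^\rt_{g,n}$ for all $g\ge 6$ and $n\ge 12g-12$.
\end{atheorem}

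The idea comes from Stavrou's work on configuration spaces of surfaces \cite{Stavrou}. The \textit{weight} of an irreducible representation of $\Sp_{2g}$ is the least tensor power of the standard representation in which it occurs. Stavrou shows that the top weight part of a representation survives in a complicated quotient by bounding the weight of the whole kernel, without computing that kernel. Here this takes the following form. The class $\Psi$ has coefficients in the representation $V_{1,1,1}$ of weight $3$, and its basic quadratic relation is $V_{2,2}\subset\Lambda^2V_{1,1,1}$, of weight $4$ (see \cite{KM,PTY}). In degree $k$, the ideal generated by $V_{2,2}$ therefore has weight at most $3k-2$. On the other hand, $\Lambda^kV_{1,1,1}$ contains $\Lambda^k\Lambda^3L$ for a Lagrangian $L$, and so has a part of weight $3k$ for all $k\le\binom g3$. This range is far longer than the cohomological dimension of $\Mcal_g$. Our task is to show that no $3$-spin relation reaches the top weight either.

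A tautological class that vanishes on an open set need not come from a tautological class on the boundary, so Theorem \ref{athm:rt} does not formally give a relation on $\Mbar_{g,n}$. For a slightly larger power we construct the boundary terms.

\begin{atheorem}\label{athm:stable}
Let $g\ge 8$ and $n\ge 18g-12$. There is an element of $\Scal_{g,n}$ of degree $12g-8$, not in $\Pcal_{g,n}+\Zcal_{g,n}$, whose cohomology class and rational Abel--Jacobi invariant on $\Mbar_{g,n}$ both vanish. Hence the $3$-spin relations are incomplete in the cohomology of $\Mcal_{g,n}^\ct$ and $\Mbar_{g,n}$. They remain so after all relations of genus less than $g$ are glued in.
\end{atheorem}

\begin{remark}
We do not prove vanishing in the Chow ring, where \cite{OpenAI} remains the only counterexample known to us. Beilinson's conjecture on the injectivity of the Abel--Jacobi map over $\overline\QQ$ would turn Theorem \ref{athm:stable} into a Chow counterexample for every $g\ge 8$. We prove nothing about genus $g\le 5$, or about the Faber--Zagier conjecture on $\Mcal_g$.
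\end{remark}

Pixton observed that his relations in positive genus are generated by $\Sfrak_n$-invariant ones \cite[\S 3]{Pixton}, and this is the property we exploit. One might hope to repair the conjecture by allowing a bounded number of types of marking. Call a relation \textit{$r$-coloured} if it is invariant under a Young subgroup of $\Sfrak_n$ with at most $r$ factors.

\begin{atheorem}\label{athm:colours}
Let $g\ge 10$ and $r\le g/3$. The relation $\Psi^{[4g-4]}=0$ cannot be obtained from the $r$-coloured cohomological relations on the spaces $\Ccal_g^m$, $m\ge0$, by sums, products with tautological classes, pullbacks and pushforwards.
\end{atheorem}

\subsection{Conventions and attributions}
We work over $\mathbb C$ with rational coefficients, and $g\ge2$ unless stated otherwise. The degree of a tautological class is its complex codimension.

The number of markings in \cite{OpenAI} is exactly $3k$ for the largest $k$ allowed in Theorem \ref{athm:rt}. The mechanism that excludes the $3$-spin relations there is thus presumably akin to that of Section \ref{sec:F}, and we claim no priority for it. Our contribution is the range of genera and markings in the three theorems, and the extension over the boundary in that range. The bundles of Section \ref{sec:bundles} are abelian cycles in the sense of \cite{CF}. Section \ref{sec:stable} uses the intersection forms of de Cataldo--Migliorini \cite{dCM}, and follows a suggestion of Petersen--Tavakol--Yin \cite{PTY} to look for tautological classes in intersection cohomology.

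\subsection{Structure of the paper}
Section \ref{sec:recollections} moves the problem from the strata algebra to $\Ccal_g^n$ and proves that $\Psi^{[k]}$ vanishes. Section \ref{sec:F} builds an algebra that retains the top weight and deduces Theorems \ref{athm:rt} and \ref{athm:colours}. It relies on Theorem \ref{thm:lowdegree}, whose geometric proof is deferred to Section \ref{sec:bundles}. Section \ref{sec:stable} proves Theorem \ref{athm:stable}.

\section{Powers of the Gross--Schoen cycle}\label{sec:recollections}

\subsection{Recollections}
\subsubsection{The algebras $\Dcal_n$}
Let $\Dcal_n$ be the commutative algebra generated by $\kappa_j$ for $j\ge1$, by $K_1,\ldots,K_n$, and by $\Delta_{ij}=\Delta_{ji}$ for $i\neq j$, subject to
\begin{equation}\label{eq:Drelations}
\Delta_{ij}\Delta_{jl}=\Delta_{ij}\Delta_{il},\qquad \Delta_{ij}K_i=\Delta_{ij}K_j,\qquad \Delta_{ij}^2=-K_i\Delta_{ij}.
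\end{equation}
For $S\subset[n]$, write $\Delta_S=\prod_{j\in S\setminus i}\Delta_{ij}$ and $K_S=K_i$, where $i=\min S$. Then $\Dcal_n$ is spanned by the products of a $\kappa$-monomial with $\prod_S\Delta_SK_S^{a_S}$, where $S$ runs over the blocks of a partition of $[n]$.

For every $h\ge2$ there is an evident homomorphism $q_h:\Dcal_n\to H^*(\Ccal_h^n)$. By Looijenga \cite[Theorem 2.3]{Looijenga}, in a range of degrees that grows with $h$, the ring $H^*(\Ccal_h^n)$ is free over $H^*(\Mcal_h)$ on the classes $\prod_S\Delta_SK_S^{a_S}$. The $\kappa_j$ are algebraically independent in such a range \cite{Miller}. So the spanning set is a basis, and
\begin{equation}\label{eq:stableinjective}
\text{in each fixed degree, $q_h$ is injective for all large $h$.}
\end{equation}

Forgetting the last point gives a pullback $p^*:\Dcal_{n-1}\to\Dcal_n$. It also gives a \textit{genus $g$ pushforward} $p_*$, which is $\Dcal_{n-1}$-linear with $p_*\Delta_{in}=1$ and $p_*K_n^{j+1}=\kappa_j$. Here $\kappa_0=2g-2$ and $\kappa_{-1}=0$. Pullbacks and pushforwards along diagonals are composites of these maps with products and relabellings.

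\subsubsection{The algebras $\Tcal_n$}
We use the formal products, pullbacks and pushforwards on strata algebras, as in \cite{Pixton,PPZ}. It is convenient not to bound the degrees of the decorations. Instead, we count a graph as an element of $\Pcal_{g,n}$ if its decoration at some vertex exceeds the dimension of the moduli space of that vertex.

The subspace $\Zcal_{g,n}$ is an ideal, preserved by forgetful pullbacks and pushforwards. The quotient $\Tcal_n=\Scal_{g,n}/\Zcal_{g,n}$ has a basis of decorated rooted trees whose non-root vertices have genus $0$. Its product and its pullbacks do not depend on the genus of the root. The forgetful pushforward depends on that genus only through $\kappa_0$, and so is an affine function of it. For $\alpha\in\Tcal_n$, let $\alpha_h\in H^*(\Mcal_{h,n}^\rt)$ be the class obtained by giving the root genus $h$.

Lift $\kappa_j$, $K_i$ and $\Delta_{ij}$ to $\Scal_{g,n}$ as the pullbacks of $\kappa_j\in\Scal_{g,0}$, of $\psi_1\in\Scal_{g,1}$, and of the rational tail divisor in $\Scal_{g,2}$. This lifts any polynomial $\gamma$ in these generators to an element $\widetilde\gamma$. For $S\subset[n]$ with $|S|\ge2$, let $\xi_S$ be the map that glues on a rational tail carrying $S$. Modulo trees with an edge, we have $\psi_i=\widetilde K_i$ and $\kappa_j=\widetilde\kappa_j+\sum_i\widetilde K_i^j$. Hence $\Tcal_n$ is spanned by the elements
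\begin{equation}\label{eq:spanning}
\widetilde\gamma\qquad\text{and}\qquad \xi_{S*}(\beta'\otimes\beta''),\quad \beta'\in\Tcal_{n-|S|+1},\ \ \beta''\in\Scal_{0,|S|+1}.
\end{equation}

\subsubsection{The $3$-spin relations}
For $g\ge 0$, $d\ge0$ and $\abold\in\{0,1\}^n$, with $2g-2+n>0$, Pandharipande, Pixton and Zvonkine \cite{PPZ} define an element $\Rcal^d_{g,\abold}\in\Scal_{g,n}$ of degree $d$. Write $|\abold|=\sum a_i$. We need only three facts from their paper.
\begin{enumerate}
\item[(P1)] The definition is compatible with relabelling, and the image of $\Rcal^d_{g,\abold}$ in $\Tcal_n$ depends only on the parity of $g$. This is visible in their Definition 0.1.
\item[(P2)] The classes $2^g\sum_d\Rcal^d_{g,\abold}$ form a cohomological field theory with unit, a rescaling of the shifted Witten class. In particular, in cohomology, $\Rcal^d_{g,(\abold,0)}=p^*\Rcal^d_{g,\abold}$ and
$$\xi_S^*\Rcal^d_{g,\abold}=\sum_{a\in\{0,1\}}\ \sum_{d'+d''=d}\Rcal^{d'}_{g,(\abold_{S^c},a)}\otimes\Rcal^{d''}_{0,(\abold_S,1-a)}.$$
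\item[(P3)] If $3d>g-1+|\abold|$, then $\Rcal^d_{g,\abold}$ vanishes in cohomology. This is their Theorem 1.
\end{enumerate}
Apart from the graphs that vanish by dimension, $\Pcal_{g,n}$ is spanned by the elements obtained as follows. Start with a relation from (P3), multiply it by any class, forget some markings, and glue the result to arbitrary classes along a stable graph. This includes Pixton's original relations \cite[\S 3]{PPZ}.

\subsection{Contracting the tails}
Let $\rho:\Mcal^\rt_{h,n}\to\Ccal_h^n$ be the contraction of the rational tails. It is proper and birational.

\begin{lemma}\label{lem:c}
There is a unique degree-preserving linear map $c:\Tcal_n\to\Dcal_n$ with $q_h(c(\alpha))=\rho_*\alpha_h$ for all $h\ge2$. It commutes with relabelling, with $p^*$, and with $p_*$ in any genus. Moreover $c(1)=1$, $c(\widetilde\gamma\alpha)=\gamma\, c(\alpha)$, and
\begin{equation}\label{eq:cgluing}
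c\big(\xi_{S*}(\beta'\otimes\beta'')\big)=\Big(\int_{\Mbar_{0,|S|+1}}\beta''\Big)\,\Delta_S\,c(\beta'),
\end{equation}
where the glued marking of $\beta'$ is given the label $\min S$.
\end{lemma}
\begin{proof}
All the listed identities hold for $\rho_*$ in cohomology, in every genus. By \eqref{eq:spanning} and induction on $n$, each $\alpha$ therefore has some $c(\alpha)$ with the required property. By \eqref{eq:stableinjective} this element is unique, and the identities hold in $\Dcal_n$. For $p_*$, this argument gives the identity only in large genus. Both sides are affine functions of the genus, so it holds in every genus.
\end{proof}

We also write $c$ for the composite $\Scal_{g,n}\to\Tcal_n\to\Dcal_n$.

\subsection{The vanishing}
\begin{proposition}\label{prop:vanishing}
If $k\ge 4g-4$, then $q_g(\Psi^{[k]})=0$.
\end{proposition}
\begin{proof}
The class $\Psi_{123}$ vanishes on a fibre $C^3$. Indeed, by symmetry it suffices to pair \eqref{eq:GS} with $u\otimes v\otimes1$, for $u,v\in H^1(C)$, and with $[\mathrm{pt}]\otimes1\otimes1$. The results are $\langle u,v\rangle-\langle u,v\rangle$ and $1-2+1$. So each factor of $\Psi^{[k]}$ lies in the first step of the Leray filtration of $\Ccal_g^{3k}\to\Mcal_g$. This filtration is multiplicative, so $\Psi^{[k]}$ lies in its $k$th step. That step is zero, because the mapping class group has virtual cohomological dimension $4g-5$ by Harer \cite{Harer}.
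\end{proof}

\section{The algebra $F$}\label{sec:F}
We now evaluate tautological classes in an algebra that behaves like the cohomology of a surface bundle over a torus of dimension $\binom g3$. For $g\ge6$ no such bundle exists, but the $3$-spin relations will not detect this.

\subsection{Frobenius algebras}\label{subsec:frobenius}
Let $B$ be a graded-commutative $\QQ$-algebra. A \textit{Frobenius algebra} over $B$ is a graded-commutative $B$-algebra $F$, free of finite rank, with a $B$-linear trace $\varepsilon:F\to B$ of degree $-2$ for which the pairing $\varepsilon(uv)$ is perfect. Tensor powers of $F$ are taken over $B$, with the Koszul sign rule.

The \textit{diagonal} $\Delta\in F^{\otimes2}$ is determined by $(\id\otimes\varepsilon)(\Delta\cdot(1\otimes u))=u$ for all $u\in F$. It is symmetric and satisfies $\Delta\cdot(u\otimes1)=\Delta\cdot(1\otimes u)$. Let $-K\in F$ be the image of $\Delta$ under multiplication, and put $\kappa_j=\varepsilon(K^{j+1})$. These elements satisfy \eqref{eq:Drelations}, so they define ring homomorphisms
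$$\phi_F:\Dcal_n\to F^{\otimes n}$$
that commute with relabelling and with $p^*$. If $\varepsilon(1)=0$ and $\varepsilon(K)=2g-2$, then they also carry the genus $g$ pushforward to $\id\otimes\varepsilon$.

\subsection{The construction}
Let $H$ be the first cohomology of a closed genus $g$ surface $\Sigma$, with symplectic basis $x_1,y_1,\ldots,x_g,y_g$, so that $\langle x_i,y_j\rangle=\delta_{ij}$. Let $L$ be the span of the $x_i$. From now on
$$B=\Lambda(\Lambda^3L)$$
is the exterior algebra on $\binom g3$ generators $t_{ijl}=x_i\wedge x_j\wedge x_l$, each placed in degree $1$.

\begin{definition}\label{def:F}
Let $\varepsilon:B\otimes\Lambda H\to B$ be the $B$-linear map given by the intersection pairing on $\Lambda^2H$, by the projection $\Lambda^3H\to\Lambda^3L\subset B$ that kills the $y_i$, and by zero on the other exterior powers. Let $F$ be the quotient of $B\otimes\Lambda H$ by the ideal of those $u$ with $\varepsilon(uv)=0$ for all $v$.
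\end{definition}

Put $\omega=x_1y_1$. Pairing both sides with the monomials of $\Lambda H$ shows that in $F$
\begin{equation}\label{eq:products}
x_iy_j=\delta_{ij}\omega,\qquad y_iy_j=0,\qquad x_ix_j=-\sum_lt_{ijl}\,y_l,\qquad \omega H=0.
\end{equation}
So $1,x_i,y_i,\omega$ span $F$ over $B$. Their Gram matrix is that of $H^*(\Sigma)$, which is invertible. Hence they form a basis, $F$ is a Frobenius algebra, and $F^{\otimes n}=B\otimes H^*(\Sigma)^{\otimes n}$ as a module. We find
$$\Delta=\omega\otimes1+1\otimes\omega-\sum_i(x_i\otimes y_i-y_i\otimes x_i),\qquad K=(2g-2)\omega.$$
Thus $\phi=\phi_F$ commutes with the genus $g$ pushforward. Since $K^2=0$ and $\kappa_j=0$ for $j\ge 1$, a look at the basis of $\Dcal_n$ shows that
\begin{equation}\label{eq:highdegree}
\text{$\phi$ vanishes on $\Dcal_n$ in degrees greater than $n$.}
\end{equation}

The group $\GL(L)$ acts on $L$, and dually on the span of the $y_i$. The trace $\varepsilon$ is equivariant for this action, so the image of $\phi$ consists of $\GL(L)$-invariants.

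We shall also use the quotient $B'$ of $B$ by all $t_{ijl}$ with $1\notin\{i,j,l\}$, and the map $\phi'$ attached to the Frobenius algebra $B'\otimes_BF$.

\subsection{The top weight survives}
\begin{proposition}\label{prop:survives}
We have $\phi(\Psi^{[k]})\neq0$ for $k\le\binom g3$, and $\phi'(\Psi^{[k]})\ne0$ for $k\le\binom{g-1}2$.
\end{proposition}
\begin{proof}
The part of $\phi(\Psi_{123})$ of degree $0$ in $B$ is the class of $\Psi_{123}$ on $\Sigma^3$, which is zero. In \eqref{eq:GS}, a generator of $B$ can only arise from the term $\Delta_{12}\Delta_{13}$, through a product $x_ix_j$ in the first slot. By \eqref{eq:products},
$$\phi(\Psi_{123})=\sum_{i,j,l}t_{ijl}\,y_i\otimes y_j\otimes y_l.$$
For an increasing triple $I=(i,j,l)$, write $y_I=y_i\otimes y_j\otimes y_l$. The coefficient of $y_{I_1}\otimes\cdots\otimes y_{I_k}$ in $\phi(\Psi^{[k]})$ is $\pm t_{I_1}\cdots t_{I_k}$. It is non-zero if the triples are distinct. It stays non-zero in $B'$ if they also all contain $1$.
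\end{proof}

\subsection{Coloured relations are annihilated}
For $\gamma\in\Dcal_n$, let $\phi_k(\gamma)$ be the component of $\phi(\gamma)$ of degree $k$ in $B$. The next statement says that $F$ is geometric in low degrees. It is proved in Section \ref{sec:bundles}.

\begin{theorem}\label{thm:lowdegree}
If $q_g(\gamma)=0$ and $3k\le g$, then $\phi_k(\gamma)=0$.
\end{theorem}

Symmetry confines a relation to exactly these low degrees.

\begin{corollary}\label{cor:coloured}
Suppose that $\gamma\in\Dcal_n$ is $r$-coloured and $q_g(\gamma)=0$. If $r=1$, then $\phi(\gamma)=0$. If $r\le g/3$, then $\phi'(\gamma)=0$.
\end{corollary}
\begin{proof}
Suppose that a basis element $t_{I_1}\cdots t_{I_k}\,u_1\otimes\cdots\otimes u_n$, with each $u_s$ among $1,x_i,y_i,\omega$, occurs in $\phi(\gamma)$. Invariance under the diagonal torus of $\GL(L)$ gives, for each $i$,
$$\#\{s:u_s=y_i\}=\#\{s:u_s=x_i\}+\#\{j:i\in I_j\}.$$
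The element $y_i$ is odd, so transposing two slots that both contain $y_i$ changes the sign of this basis element. Hence $y_i$ occurs at most once in each colour. It follows that each index $i$ belongs to at most $r$ of the triples.

If $r=1$, the triples are disjoint and so $3k\le g$. If the basis element survives over $B'$, then all triples contain $1$ and so $k\le r$. In both cases of the statement, Theorem \ref{thm:lowdegree} says that its coefficient is zero.
\end{proof}

\subsection{The $3$-spin relations are annihilated}
Put $\Phi=\phi\circ c:\Scal_{g,n}\to F^{\otimes n}$.

\begin{theorem}\label{thm:killsPixton}
The map $\Phi$ vanishes on $\Pcal_{g,n}+\Zcal_{g,n}$. It also vanishes on any class obtained by gluing in a cohomological relation of genus less than $g$.
\end{theorem}
\begin{proof}
We first show, by induction on $n$, that
\begin{equation}\label{eq:claim}
\Phi(\beta\,\Rcal^d_{g,\abold})=0\quad\text{for all $\beta\in\Tcal_n$, whenever $3d>g-1+|\abold|$.}
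\end{equation}
It suffices to treat the two types of $\beta$ in \eqref{eq:spanning}.

\smallskip
\emph{Case $\beta=\xi_{S*}(\beta'\otimes\beta'')$.} We have
$$c(\beta\,\Rcal^d_{g,\abold})=\sum_{a}\sum_{d'+d''=d}\Big(\int\beta''\,\Rcal^{d''}_{0,(\abold_S,1-a)}\Big)\,\Delta_S\;c\big(\beta'\,\Rcal^{d'}_{g,(\abold_{S^c},a)}\big).$$
Indeed, by (P1) and (P2) this holds after applying $q_h$ for every $h\equiv g\pmod 2$, so it holds in $\Dcal_n$ by \eqref{eq:stableinjective}. By (P3) in genus $0$, the integral vanishes unless $3d''\le|\abold_S|-a$. In that case $3d'>g-1+|\abold_{S^c}|+a$, and $\phi$ kills the last factor by induction.

\smallskip
\emph{Case $\beta=\widetilde\gamma$.} By Lemma \ref{lem:c} we may take $\beta=1$. Suppose that some $a_i$ is zero, and let $\abold'$ be $\abold$ with that entry removed. By (P1), (P2) and \eqref{eq:stableinjective} again, $c(\Rcal^d_{g,\abold})$ is the pullback of $c(\Rcal^d_{g,\abold'})$, and induction applies. Otherwise $c(\Rcal^d_{g,\abold})$ is $\Sfrak_n$-invariant, and it lies in $\ker q_g$ by (P3). Corollary \ref{cor:coloured} then shows that $\phi$ kills it. This includes the case $n=0$, and \eqref{eq:claim} follows.

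\smallskip
Since $\Phi$ commutes with forgetful pushforwards, it kills all pushforwards of the classes in \eqref{eq:claim}. By \eqref{eq:highdegree} it also kills $\Scal_{g,m}$ in degrees greater than $3g-3+m$. Now consider a class glued along a stable graph, with a relation at one vertex. If the graph has no vertex of genus $g$, the class lies in $\Zcal_{g,n}$, where $c$ vanishes. Otherwise, by \eqref{eq:cgluing}, its image under $\Phi$ is a multiple of $\Phi$ of the class at the root, times the integrals of the classes at the genus $0$ vertices. The factor that belongs to the relation is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{athm:rt}]
The class vanishes by Proposition \ref{prop:vanishing}. Its image under $\Phi$ is $\phi(\Psi^{[k]})$, which is non-zero by Proposition \ref{prop:survives}. Now apply Theorem \ref{thm:killsPixton}. Finally, $4g-4\le\binom g3$ for all $g\ge6$.
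\end{proof}

\begin{proof}[Proof of Theorem \ref{athm:colours}]
The kernels of $\phi'$ are ideals, closed under relabellings, pullbacks and pushforwards. They contain the $r$-coloured relations by Corollary \ref{cor:coloured}. For $g\ge10$ we have $4g-4\le\binom{g-1}2$, so they do not contain $\Psi^{[4g-4]}$.
\end{proof}

\section{A supply of surface bundles}\label{sec:bundles}
We realise the low degree part of $F$ by bundles over tori. Fix $k$ with $3k\le g$, and put $I_j=(3j-2,3j-1,3j)$ for $1\le j\le k$.

\subsection{The bundle}
Choose disjoint subsurfaces $\Sigma^{(0)},\ldots,\Sigma^{(k)}$ of $\Sigma$, each with one boundary component. For $j\ge1$, let $\Sigma^{(j)}$ have genus $3$ and support the classes $x_i,y_i$ with $i\in I_j$. Let $\Sigma^{(0)}$ support the remaining basis elements.

We use the following result of Johnson \cite{Johnson80,Johnson83}. Take a diffeomorphism of a closed genus $3$ surface that fixes a disc and acts trivially on homology. Lift the degree $1$ classes of the surface to its mapping torus so that they vanish on the section through the disc. The triple cup product of the lifts is an alternating trilinear form, the Johnson invariant, and every integral alternating trilinear form arises in this way.

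For $j\ge1$ we may therefore choose a diffeomorphism $f_j$, supported in $\Sigma^{(j)}$ and trivial on homology, whose form is $1$ on $x_{3j-2}\wedge x_{3j-1}\wedge x_{3j}$ and $0$ on all other basis trivectors. The $f_j$ commute, so they define a bundle $\pi:E\to T=(S^1)^k$ with fibre $\Sigma$. Let $\theta_1,\ldots,\theta_k$ be the standard basis of $H^1(T)$. Define $\chi:B\to H^*(T)$ by sending $t_{I_j}$ to $\theta_j$, and all other generators $t_I$ to zero.

\begin{proposition}\label{prop:bundle}
As Frobenius algebras over $H^*(T)$, we have $H^*(E)\cong H^*(T)\otimes_BF$, where the trace on $H^*(E)$ is $\pi_*$.
\end{proposition}
\begin{proof}
For $j\ge1$, collapsing the complement of $\Sigma^{(j)}$ and projecting $T$ to its $j$th circle maps $E$ to the closed-up mapping torus of $f_j$. Lift the basis elements supported in $\Sigma^{(j)}$ to $E$ by pulling back the lifts described above. Lift those supported in $\Sigma^{(0)}$ by pulling back from the surface $\Sigma^{(0)}/\partial\Sigma^{(0)}$. By the Leray--Hirsch theorem, we obtain a surjection
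$$H^*(T)\otimes\Lambda H\to H^*(E).$$

Lifts from different subsurfaces have disjoint supports, so their products vanish. Products of four lifts from one subsurface vanish for reasons of dimension, as do products of three lifts from $\Sigma^{(0)}$. The map $\pi_*$ sends a product of two lifts to their intersection number. It sends a product of three lifts from $\Sigma^{(j)}$ to $\theta_j$ times the value of the form of $f_j$. Thus the surjection carries the trace of Definition \ref{def:F}, specialised by $\chi$, to $\pi_*$.

The pairing on $H^*(E)$ is perfect, so the surjection factors through $H^*(T)\otimes_BF$. Both modules are free of rank $2g+2$, so it is an isomorphism.
\end{proof}

\subsection{Detecting the low degrees}
\begin{proof}[Proof of Theorem \ref{thm:lowdegree}]
The class of the fibrewise diagonal of $E$ is the element $\Delta$ of Section \ref{subsec:frobenius}, and its self-intersection is the vertical Euler class $-K$. So, by Proposition \ref{prop:bundle}, the pullback of $q_g(\gamma)$ to the $n$th fibre power of $E$ is $(\chi\otimes\id)\phi(\gamma)$. As $q_g(\gamma)=0$, the coefficient of $t_{I_1}\cdots t_{I_k}$ in $\phi(\gamma)$ vanishes.

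View $\phi_k(\gamma)$ as a $\GL(L)$-equivariant map $\Lambda^k\Lambda^3L^*\to H^*(\Sigma)^{\otimes n}$, and let $e_i$ be the basis dual to $x_i$. We have just shown that its kernel contains
$$w=(e_1\wedge e_2\wedge e_3)\wedge\cdots\wedge(e_{3k-2}\wedge e_{3k-1}\wedge e_{3k}).$$
The kernel is stable under $\GL(L^*)$, and hence, by Zariski density, under all endomorphisms of $L^*$. These carry $w$ to every monomial of $\Lambda^k\Lambda^3L^*$. Therefore $\phi_k(\gamma)=0$.
\end{proof}

\section{The relations on stable curves}\label{sec:stable}
Fix $n$, let $\pi:\Mbar_{g,n}\to\Mbar_g$ be the forgetful map, and put $\Kcal=R\pi_*\QQ$. The proof of Proposition \ref{prop:vanishing} does not apply to $\pi$, because $\Psi$ need not vanish on singular fibres. We correct this with a tautological operator that removes the summands of $\Kcal$ supported on the boundary.

\subsection{Tautological operators}
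Let $p,p':\Mbar_{g,2n}\to\Mbar_{g,n}$ remember the first and the last $n$ markings, respectively. An element $\gamma\in\Scal_{g,2n}$ of degree $n$ defines the operator
$$T_\gamma(\alpha)=p_*(\gamma\cdot p'^*\alpha).$$
It acts compatibly on $\Scal_{g,n}$, on Chow groups, on cohomology and on intermediate Jacobians. Since $p$ and $p'$ are proper maps of smooth stacks over $\Mbar_g$, its action on cohomology comes from an endomorphism of $\Kcal$.

We call $T_\gamma$ a \textit{boundary operator} if $\gamma\in\Zcal_{g,2n}$. In that case it takes values in $\Zcal_{g,n}$, and it acts by zero on $\Kcal$ over $\Mcal_g$.

\begin{lemma}\label{lem:Pi}
Let $\Pi$ be the operator given by the lift of $\prod_{i=1}^n(\Delta_{i,n+i}-\eta_i)$. Over $\Mcal_g$ it annihilates $R^j\pi_*\QQ$ for $j>n$. If $\Phi(\alpha)\in B\otimes H^{\otimes n}$, then $\Phi(\Pi\alpha)=\Phi(\alpha)$.
\end{lemma}
\begin{proof}
The correspondence $\Delta_{12}-\eta_1$ acts on the cohomology of a curve $C$, and on $F$, by $P(u)=u-\omega\,\varepsilon(u)$. This kills $\omega$ and fixes $1$ and $H$. On the fibre of $\pi$ over $C$, the operator $\Pi$ acts by $\rho^*P^{\otimes n}\rho_*$, which proves the first claim. Lemma \ref{lem:c} gives $\Phi\circ\Pi=P^{\otimes n}\circ\Phi$, which proves the second.
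\end{proof}

The next lemma supplies enough boundary operators. We use freely that the monodromy of a smooth projective family is semisimple \cite{Deligne}.

\begin{lemma}\label{lem:invariants}
Let $h\ge 0$ and $2h-2+m>0$. Let $W$ be the fibre of $\Mbar_{h,m+s}\to\Mbar_{h,m}$ over a smooth pointed curve $C$. Every class in $H^*(W)$ invariant under $\pi_1(\Mcal_{h,m})$ is the restriction of a tautological class.
\end{lemma}
\begin{proof}
We induct on $s$. The complement of the boundary divisors $D\subset W$ is also an open subset of $C^s$. All smooth compactifications of it have the same image in its cohomology \cite[3.2.17]{Deligne}. Together with \cite[8.2.8]{Deligne}, this shows that
$$H^j(C^s)\oplus\bigoplus_DH^{j-2}(D)\to H^j(W)$$
is onto. By semisimplicity it is onto on invariants. By Weyl's theorem, the $\Sp_{2h}$-invariants of $H^*(C^s)$ are generated by diagonals and point classes, and these are tautological. Each $D$ is the product of a fibre of the same kind, with smaller $s$, and a space $\Mbar_{0,l}$. The cohomology of the latter is tautological \cite{Keel}, so induction applies.
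\end{proof}

\subsection{Removing one stratum}
Let $\Gamma$ be a stable graph of genus $g$ with no legs and $e\ge1$ edges. Let $a$ be the inclusion into $\Mbar_g$ of the locally closed stratum of curves with dual graph $\Gamma$. For a constructible complex $\Gcal$, put
$$N_\Gamma(\Gcal)=\im\big(\Hcal^*(a^!\Gcal)\to\Hcal^*(a^*\Gcal)\big).$$
This is an additive functor of $\Gcal$.

\begin{proposition}\label{prop:EGamma}
There is a boundary operator $E_\Gamma$ that acts as the identity on $N_\Gamma(\Kcal)$.
\end{proposition}
\begin{proof}
Write $\Mbar_\Gamma=\prod_v\Mbar_{g_v,n_v}$, with interior $\Mcal_\Gamma$. The latter is an \'etale cover of the stratum, of degree $|\Aut\Gamma|$. Put
$$Y=\coprod_{f:[n]\to V(\Gamma)}\ \prod_v\Mbar_{g_v,\,n_v+|f^{-1}(v)|}.$$
It has a gluing map $\iota:Y\to\Mbar_{g,n}$ and a forgetful map to $\Mbar_\Gamma$. Take $z\in\Mcal_\Gamma$ with image $b\in\Mbar_g$, and let $X_b=\pi^{-1}(b)$. The fibre $Y_z$ is smooth and projective of dimension $n$, and it surjects onto $X_b$. On stalks, $\iota_*$ and $\iota^*$ give maps
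$$i_z:H^{j-2e}(Y_z)\to H^j(X_b),\qquad r_z:H^j(X_b)\to H^j(Y_z).$$
Let $N\subset H^*(X_b)$ be the stalk of $N_\Gamma(\Kcal)$ at $b$.

\smallskip
\emph{Step 1: $N=\im i_z$, and $r_z$ is injective on $N$.} In local coordinates, $\pi$ is the product of a submersion and a monomial map. The monomial map sends the smoothing parameters of a chain of nodes to their product. Hence $\pi$ is topologically locally trivial along the stratum. Also, the preimage $X'$ of an algebraic slice transversal to the stratum at $b$, taken in an \'etale chart, is smooth of dimension $n+e$ near $X_b$. So $N$ is, in degree $j$, the image of
$$u:H_{2n+2e-j}(X_b)\cong H^j_{X_b}(X')\to H^j(X_b),$$
and $i_z$ is the composite of $u$ with $H_*(Y_z)\to H_*(X_b)$.

The map $u$ is a morphism of mixed Hodge structures. By \cite[8.2.4, 8.2.5]{Deligne}, its target has weights at most $j$, and the part of weight less than $j$ is $\ker r_z$. Dually, $H^j_{X_b}(X')$ has weights at least $j$, and its part of weight $j$ is the image of the homology of $Y_z$. Both claims follow from the strictness of $u$.

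\smallskip
\emph{Step 2: a partial inverse.} The maps $\nu=r_zi_z$ form a morphism of semisimple local systems on $\Mcal_\Gamma$. So there is a morphism of local systems $\sigma:H^*(Y_z)\to H^{*-2e}(Y_z)$ with $\nu\sigma\nu=\nu$. By Step 1 this gives $i_z\sigma r_zi_z=i_z$. Thus $i_z\sigma r_z$ is the identity on $N$, for every $z$.

\smallskip
\emph{Step 3: $\sigma$ is tautological.} By Poincar\'e duality, $\sigma$ is given by a monodromy-invariant class in $H^{2n-2e}(Y_z\times Y_z)$. Define $Y'$ in the same way as $Y$, but with $2n$ markings. The map $Y'_z\to Y_z\times Y_z$ is birational, so the pullback of our class to $Y'_z$ induces the same map $\sigma$.

Apply Lemma \ref{lem:invariants} at each vertex, and use the K\"unneth formula. We find that this pullback is the restriction of a tautological class of degree $n-e$ on $Y'$. Push that class forward to $\Zcal_{g,2n}$, divide by $|\Aut\Gamma|$, and let $E_\Gamma$ be the resulting boundary operator. On the stalk of $\Kcal$ at $b$, it acts as the average of $i_z\sigma r_z$ over the points $z$ above $b$. By Step 2, this is the identity on $N$.
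\end{proof}

\subsection{Removing all strata}
Taking the graphs $\Gamma$ in any order, put
$$Q=\Pi\circ\prod_\Gamma(\id-E_\Gamma).$$

\begin{theorem}\label{thm:nilpotent}
The operator $Q$ is nilpotent on $H^d(\Mbar_{g,n})$ for all $d>n+6g-6$.
\end{theorem}
\begin{proof}
Work on a connected \'etale chart $U$ of $\Mbar_g$, over which $\pi$ is a projective map of smooth varieties. The algebra of endomorphisms of $\Kcal|_U$ is finite-dimensional. By Fitting's lemma we can therefore write $\Kcal|_U=\Kcal'\oplus\Kcal''$, with $Q$ invertible on $\Kcal'$ and nilpotent on $\Kcal''$. By the decomposition theorem \cite{BBD,dCM}, $\Kcal'$ is a sum of shifted simple intersection complexes.

One factor of $Q$ acts by zero on $N_\Gamma(\Kcal)$, so $Q$ does too. Hence $N_\Gamma(\Kcal')=0$ for every $\Gamma$. If the support of a summand had its generic point in the stratum of $\Gamma$, then $a^!$ and $a^*$ would agree on that summand near that point, and $N_\Gamma$ of it would be non-zero. So the support of every summand of $\Kcal'$ meets the locus of smooth curves. There $\pi$ is smooth and $Q=\Pi$. By Lemma \ref{lem:Pi},
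$$\Kcal'\cong\bigoplus_{j\le n}IC(\mathbb W_j)[-j]$$
for local systems $\mathbb W_j$ on that locus, where $IC(\mathbb W)$ restricts to $\mathbb W$ in degree $0$.

The sheaf $\Hcal^s(IC(\mathbb W))$ is supported in codimension at least $s$. Let $\Gcal^j$ be the Fitting summand of $R^j\pi_*\QQ$ on which $Q$ is invertible. It restricts to $\Hcal^j(\Kcal')$ on each chart, so it is supported in codimension at least $j-n$. Hence $H^l(\Mbar_g;\Gcal^j)$ can be non-zero only if
$$l\le 6g-6-2\max(0,j-n),$$
and this forces $l+j\le n+6g-6$. Thus $Q$ is nilpotent on every term of total degree $d$ in the Leray spectral sequence of $\pi$, and so on $H^d(\Mbar_{g,n})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{athm:stable}]
Put $k=6g-4$, so that $k\le\binom g3$ for $g\ge8$. First let $n=3k$. Both $4k$ and $4k-1$ exceed $n+6g-6$. By Theorem \ref{thm:nilpotent}, some power $Q^m$ annihilates $H^{4k}(\Mbar_{g,n})$ and $H^{4k-1}(\Mbar_{g,n})$. Consider
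$$\alpha=Q^{2m}\,\widetilde{\Psi^{[k]}}\in\Scal_{g,n},$$
which has degree $2k=12g-8$. The first application of $Q^m$ makes the cycle homologically trivial. The second kills its Abel--Jacobi invariant, because $Q^m$ acts by zero on the rational intermediate Jacobian of $H^{4k-1}$.

On the other hand, $\Phi\circ E_\Gamma=0$ for every $\Gamma$, and $\phi(\Psi^{[k]})$ lies in $B\otimes H^{\otimes n}$. Lemma \ref{lem:Pi} and Proposition \ref{prop:survives} give
$$\Phi(\alpha)=\phi(\Psi^{[k]})\neq0.$$
For $n>3k$, pull $\alpha$ back along the forgetful map. This preserves both vanishings, and replaces $\Phi(\alpha)$ by $\Phi(\alpha)\otimes1\otimes\cdots\otimes1$.

The statements about $\Mbar_{g,n}$ now follow from Theorem \ref{thm:killsPixton}. Those about $\Mcal_{g,n}^\ct$ follow as well, since every graph that is not of compact type lies in $\Zcal_{g,n}$.
\end{proof}

\begin{thebibliography}{CKPPPS}
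\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).
\bibitem[CKPPPS]{CKPPPS} S.~Canning, B.~Kong, R.~Pandharipande, D.~Petersen, A.~Pixton and J.~Schmitt, \emph{A new tautological relation on $\Mbar_{2,14}$ in cohomology}, arXiv:2611.17536.
\bibitem[CLS]{CLS} S.~Canning, H.~Larson and J.~Schmitt, \emph{The Gorenstein property and Pixton's conjecture for compact type moduli}, arXiv:2607.02249.
\bibitem[CF]{CF} T.~Church and B.~Farb, \emph{Parameterized Abel--Jacobi maps and abelian cycles in the Torelli group}, J. Topol. \textbf{5} (2012).
\bibitem[dCM]{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{38} (2005).
\bibitem[Del]{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971) and \textbf{44} (1974).
\bibitem[GS]{GS} B.~Gross and C.~Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier \textbf{45} (1995).
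\bibitem[Har]{Harer} J.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. \textbf{84} (1986).
\bibitem[Jan]{Janda} F.~Janda, \emph{Relations on $\Mbar_{g,n}$ via equivariant Gromov--Witten theory of $\mathbb P^1$}, Algebr. Geom. \textbf{4} (2017).
\bibitem[Joh80]{Johnson80} D.~Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. \textbf{249} (1980).
\bibitem[Joh83]{Johnson83} D.~Johnson, \emph{A survey of the Torelli group}, Contemp. Math. \textbf{20} (1983).
\bibitem[KM]{KM} N.~Kawazumi and S.~Morita, \emph{The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes}, Math. Res. Lett. \textbf{3} (1996).
\bibitem[Kee]{Keel} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. \textbf{330} (1992).
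\bibitem[Loo]{Looijenga} E.~Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. \textbf{5} (1996).
\bibitem[Mil]{Miller} E.~Miller, \emph{The homology of the mapping class group}, J. Differential Geom. \textbf{24} (1986).
\bibitem[Ope]{OpenAI} OpenAI, \emph{A high-arity counterexample to Pixton completeness in Chow}, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem[PPZ]{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Relations on $\Mbar_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. \textbf{28} (2015).
\bibitem[PTY]{PTY} D.~Petersen, M.~Tavakol and Q.~Yin, \emph{Tautological classes with twisted coefficients}, arXiv:1705.08875.
\bibitem[Pix]{Pixton} A.~Pixton, \emph{Conjectural relations in the tautological ring of $\Mbar_{g,n}$}, arXiv:1207.1918.
\bibitem[Sta]{Stavrou} A.~Stavrou, \emph{Surface configuration kernels}, arXiv preprint, October 2025.
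\end{thebibliography}

\end{document}
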